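\documentclass{amsart}
\usepackage{fullpage,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Renormalized solutions of the Vlasov-Maxwell-Boltzmann system\\ below the speed of light}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all data of finite entropy and all cutoff cross-sections, we construct global solutions of the Vlasov-Maxwell-Boltzmann system which satisfy the renormalized equation, with no defect measure, at every velocity below the speed of light. For relativistic particles this is the whole phase space, so that we obtain renormalized solutions in the sense of DiPerna and Lions. The proof rests on a chain rule for the Lorentz force of any finite-energy field with integrable sources.

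\medskip
\noindent{\bf R\'esum\'e.} Pour toute donn\'ee d'entropie finie et toute section efficace tronqu\'ee, nous construisons des solutions globales du syst\`eme de Vlasov-Maxwell-Boltzmann qui v\'erifient l'\'equation renormalis\'ee, sans mesure de d\'efaut, aux vitesses inf\'erieures \`a celle de la lumi\`ere. Dans le cas relativiste, ce sont des solutions renormalis\'ees au sens de DiPerna et Lions.
\end{abstract}

\maketitle

\section{Introduction}

This note deals with the Vlasov-Maxwell-Boltzmann system
\begin{equation}\label{VB}
\cT f:=\partial_t f+u(v)\cdot\nabla_x f+F\cdot\nabla_v f=Q(f,f),\qquad F=E+u(v)\wedge B,
\end{equation}
\begin{equation}\label{Max}
\partial_tE-\nabla_x\wedge B=-j,\qquad \partial_tB+\nabla_x\wedge E=0,\qquad
\nabla_x\cdot E=\rho-1,\qquad\nabla_x\cdot B=0,
\end{equation}
where $t\ge0$, $x,v\in\R^3$, $f\geq 0$, $\rho=\int f\,dv$ and $j=\int fu\,dv$. The velocity $u=\nabla e$ derives from the kinetic energy, which is $e(v)=|v|^2/2$ for \emph{Newtonian} particles and $e(v)=\sqrt{1+|v|^2}$ for \emph{relativistic} ones. The speed of light is $1$, and we set
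\[
\V=\{v\in\R^3:|u(v)|<1\}.
\]
This is the unit ball in the first case and all of $\R^3$ in the second. At infinity, the gas is described by the probability density $M$ proportional to $\exp(-e(v))$. The only available estimate for large data is the entropy inequality
\begin{equation}\label{entropy}
\begin{gathered}
\cH(t)+\int_0^t\!\!\int_{\R^3}D(f)\,dxds\le\cH^{\ini}:=\cH(0),\\
\cH=\int_{\R^6}\Big(f\log\frac fM-f+M\Big)dxdv+\frac12\int_{\R^3}\big(|E|^2+|B|^2\big)dx,
\end{gathered}
\end{equation}
where $D(f)\geq 0$ is the entropy dissipation.

It places the force in $L^2$, which is a full derivative short of the hypotheses of the DiPerna-Lions theory of transport equations \cite{DLode}. For this reason the construction of renormalized solutions of the Boltzmann equation \cite{DLb} (see \cite{DE} for the relativistic case) has not been extended to \eqref{VB}--\eqref{Max}. Two substitutes are known for Newtonian particles. For cutoff cross-sections, Lions \cite{L3} obtained measure-valued solutions, in which the nonlinear functions of $f$ are replaced by averages against a Young measure; see also \cite{ASbook}. Ars\'enio and Saint-Raymond \cite{AS}, building on \cite{AV}, obtained an equation for $f$ itself, at two costs: the interactions must be long-range, so as to compactify the densities, and the equation contains a defect measure. Smooth solutions exist near equilibrium \cite{Guo,GS} and near vacuum \cite{CL}.

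Jabin and Masmoudi \cite{JM} proposed to approach the cutoff problem through the fact that relativistic particles are slower than light, a non-resonance already used in \cite{GlS,BGP}. They constructed the flow of the Lorentz force for finite-energy fields \emph{in vacuum}. With sources, the renormalization property was known to us only under additional regularity of $f$ and of the fields \cite{BBN}, even in the absence of collisions. (For smooth data, global regularity of the collisionless relativistic system is the subject of the recent preprint \cite{OAI}.)

We show here that, below the speed of light, one needs neither long-range interactions nor a defect measure. Our results hold for all cutoff cross-sections and all data with $\cH^{\ini}<\infty$.
\begin{itemize}
\item The relativistic system has global renormalized solutions, with no defect measure and no Young measure (Theorem \ref{main}). To our knowledge, these are the first such solutions for large data.
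\item The Newtonian system of \cite{AS} has global measure-valued solutions whose density $f$ satisfies the exact renormalized equation for $|v|<1$ (Theorem \ref{main}). If a defect measure is allowed, the Young measure can also be made arbitrarily close to a Dirac mass at all velocities (Theorem \ref{small}).
\end{itemize}
Both come from a chain rule for $\cT$ on $\V$, valid for any $L^2$ field with $L^1$ sources (Theorem \ref{chain}). It also shows that all the bounded weak solutions of the relativistic Vlasov-Maxwell system constructed in \cite{DLvm} are renormalized.

Two questions remain open. We do not obtain the exact renormalized equation for Newtonian particles with $|v|\ge1$. Nor do we remove the defect measure of \cite{AS} for long-range interactions. (Its removal is announced in \cite{LN} for hard potentials without force field; we do not use this.)

\section{Renormalized and measure-valued solutions}

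For $v\ne v_*$, the pairs $(v',v'_*)$ with $v'+v'_*=v+v_*$ and $e(v')+e(v'_*)=e(v)+e(v_*)$ are smoothly parametrized by the direction $\sigma\in\mathbb S^2$ of $v'$ in the center-of-momentum frame. Given a kernel $b(v,v_*,\sigma)\ge0$, we write $A(v,v_*)=\int b\,d\sigma$, $d\mu=b\,dvdv_*d\sigma$ and, with the usual abbreviations,
\begin{gather*}
Q(f,f)=Q^+(f,f)-fL(f),\qquad Q^+(f,f)=\iint f'f'_*\,b\,dv_*d\sigma,\qquad L(f)=\int f_*A\,dv_*,\\
D(f)=\frac14\int(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\mu .
\end{gather*}
We make two assumptions.
\begin{itemize}
\item[(H1)] As a measure on quadruples, $\mu$ is invariant under the exchanges $(v,v_*)\leftrightarrow(v',v'_*)$ and $(v,v')\leftrightarrow(v_*,v'_*)$.
\item[(H2)] For each $R>0$, the function $a_R(v_*)=\int_{|v|\le R}A(v,v_*)\,dv$ is locally bounded, and $a_R=o(e)$ at infinity.
\end{itemize}
For a Newtonian kernel $b(|v-v_*|,\cos\theta)$, (H1) is automatic and (H2) is the hypothesis of \cite{DLb}. For a relativistic kernel, which is the product of the M{\o}ller velocity and a differential cross-section, (H1) is again automatic. In that case (H2) holds, for instance, if the total cross-section is bounded.

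A function $\beta\in C^1([0,\infty))$ is called \emph{admissible} if $\beta(z)$ and $(1+z)\beta'(z)$ are bounded. Concavity is not required. All our solutions $(f,E,B)$ belong to $C([0,\infty);\text{w-}L^1_\loc)\times C([0,\infty);\text{w-}L^2)^2$, satisfy \eqref{entropy} for every $t$, and solve \eqref{Max} and $\partial_t\rho+\nabla_x\cdot j=0$ in the sense of distributions. Since $\nabla_v\cdot F=0$, the distribution $\cT g$ is defined for every bounded $g$.

Such a triple is a \emph{renormalized solution on $\V$} if $Q^+(f,f)/(1+f)$ and $L(f)$ are locally integrable and, for every admissible $\beta$,
\begin{equation}\label{ren}
\cT\beta(f)=\beta'(f)Q(f,f)\qquad\text{in }\mathcal D'\big((0,\infty)\times\R^3\times\V\big).
\end{equation}
The solutions of \cite{AS} satisfy instead the inequality $\ge$ for concave $\beta$, the difference being the defect measure.

Following \cite{L3}, the triple is a \emph{measure-valued solution} if $f=\av z$, where $\av{\cdot}$ denotes the average against a family of probability measures $P_{t,x,v}(dz)$ on $[0,\infty)$ with the following properties. For every admissible $\beta$, the function $\av\beta$ is weakly continuous in time, equals $\beta(f^\ini)$ at $t=0$, and solves
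\begin{equation}\label{mv}
\cT\av\beta=\av{\beta'}\,Q^+(f,f)-\av{z\beta'}\,L(f)\qquad\text{in }\mathcal D'\big((0,\infty)\times\R^6\big),
\end{equation}
both terms on the right being locally integrable. We also require that \eqref{entropy} remain true when $\cH(t)$ is replaced by the larger quantity
\[
\overline\cH(t)=\cH(t)+\int_{\R^6}\big(\av{z\log z}-f\log f\big)(t)\,dxdv .
\]

\section{A chain rule for the Lorentz force}

In this section the fields $E,B\in L^2_\loc$ are given, and we retain from Maxwell's equations only that
\begin{equation}\label{sources}
\partial_tE-\nabla_x\wedge B,\quad\partial_tB+\nabla_x\wedge E,\quad\nabla_x\cdot E,\quad\nabla_x\cdot B\ \in L^1_\loc .
\end{equation}
A \emph{characteristic} is an absolutely continuous solution of $\dot X=u(V)$, $\dot V=F(t,X,V)$, for fixed Borel representatives of the fields.

We compare two characteristics with the logarithmic functional of Crippa and De Lellis \cite{CD}. The part of the field whose frequencies lie away from the light cone gains a derivative, and is treated as in Bouchut and Crippa \cite{BC}. The rest is the derivative of an $H^1$ function along free trajectories, and we absorb it in a corrected distance. The main point is to evaluate the corrector at the two positions but at the \emph{same} velocity. Every error is then the distance multiplied by a product of two $L^2$ functions.

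\begin{lemma}\label{two}
Let $E,B\in L^2(\R^4)$ have compact support and satisfy \eqref{sources}. Let $u:\R^3\to\R^3$ be any smooth Lipschitz map with $|u|\le c<1$. Consider pairs of characteristics $(X_1,V_1)$, $(X_2,V_2)$, defined on a common compact interval $I\subset[0,T]$ and equal at some time of $I$, the curves and the interval being distributed according to a finite measure $\pi$. Assume that
\begin{equation}\label{occ}
\iint_I\phi(t,X_i(t))\,dtd\pi\le C\int_{\R^4}\phi\,dtdx\qquad\text{for all }\phi\ge0,\ i=1,2.
\end{equation}
Then the two characteristics coincide, $\pi$-almost surely.
\end{lemma}

\begin{proof}
Put $w=(E,B)$. Differentiating \eqref{sources} gives $(\partial_t^2-\Delta_x)w=\sum_{\alpha=0}^3\partial_\alpha J_\alpha$, where the $J_\alpha\in L^1(\R^4)$ have compact support. Fix $c<c_1<c_2<1$. Let $m(\tau,\xi)$ be even, homogeneous of degree $0$ and smooth off the origin, with $m=1$ for $|\tau|\le c_1|\xi|$ and $m=0$ for $|\tau|\ge c_2|\xi|$. We split $w=w^e+w^h$, where $w^e=m(D)w$. Both parts are in $L^2(\R^4)$.

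\smallskip
\emph{The elliptic part.} The symbol $|\xi|^2-\tau^2$ does not vanish on the support of $m$, away from the origin. Hence $w^e=\sum K_\alpha*J_\alpha$, with kernels which are homogeneous of degree $-3$ and smooth off the origin of $\R^4$. For such a kernel $K$ and for $r=|y-y'|$, split the convolution at the distance $2r$ from $y$, and use Taylor's formula in the outer region. This yields
\[
|K*J(y)-K*J(y')|\le Cr\big(\mathcal MJ(y)+\mathcal MJ(y')+\mathcal S^*J(y)\big),
\]
where $\mathcal M$ is the Hardy-Littlewood maximal operator and $\mathcal S^*$ is the maximal truncated singular integral with the Calder\'on-Zygmund kernel $\nabla K$. Both are of weak type $(1,1)$ and bounded on $L^2$ \cite{St}. Now $J_\alpha$ is the sum of an $L^2$ function and of an arbitrarily small $L^1$ function. So, for every $\kappa>0$ and outside a null set,
\begin{equation}\label{ell}
|w^e(y)-w^e(y')|\le|y-y'|\big(U(y)+U(y')\big),\qquad U=U_1+U_2,\quad\|U_1\|_{L^{1,\infty}}\le\kappa,\quad U_2\in L^2,
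\end{equation}
with $U_1,U_2\geq0$.

\smallskip
\emph{The corrector.} Let $\delta\in(0,1)$. Truncating $w^h$ in frequency to a large annulus, we get a smooth $w^\delta=(E^\delta,B^\delta)$ with $\|w^h-w^\delta\|_{L^2}\le\delta$. Fix $c<c'<c_1$. For $|p|\le c'$, we have $|\tau+p\cdot\xi|\ge c''|(\tau,\xi)|$ on the support of $1-m$, for some $c''>0$. We may thus define the smooth function
\[
\Theta(t,x,p)=(\Theta^E,\Theta^B)=(\partial_t+p\cdot\nabla_x)^{-1}w^\delta
\]
by division in Fourier variables. By Plancherel's theorem, $\nabla_x\Theta$ is bounded in $L^2(\R^4;H^3(\{|p|<c'\}))$ uniformly in $\delta$. Set
\[
G(t,x,v)=\Theta^E(t,x,u(v))+u(v)\wedge\Theta^B(t,x,u(v)),
\]
so that
\begin{equation}\label{cor}
(\partial_t+u(v)\cdot\nabla_x)G=F^\delta:=E^\delta+u(v)\wedge B^\delta .
\end{equation}
Since $H^3\subset C^1$ in dimension $3$, the function $\sup_v(|\nabla_xG|+|\nabla_x\nabla_vG|)$ is bounded in $L^2(\R^4)$ uniformly in $\delta$. So is its maximal function in $x$. A multiple $h$ of the latter satisfies $|\nabla_xG|\le h$ and, by the usual pointwise estimate of difference quotients,
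\begin{equation}\label{lip}
|G(t,x,v)-G(t,x',v)|+|\nabla_vG(t,x,v)-\nabla_vG(t,x',v)|\le|x-x'|\big(h(t,x)+h(t,x')\big)
\end{equation}
for all $t,x,x',v$.

\smallskip
\emph{The corrected distance.} Define
\begin{gather*}
W=V_1-V_2-G(t,X_1,V_1)+G(t,X_2,V_1),\qquad R=|X_1-X_2|+|W|,\\
\Lambda=1+\sum_{i=1,2}(h+|w|)(t,X_i).
\end{gather*}
The function $R$ vanishes when the characteristics meet. By \eqref{lip}, $|V_1-V_2|\le\Lambda R$. By \eqref{occ}, $\Lambda$ is bounded in $L^2(dtd\pi)$ uniformly in $\delta$. Using \eqref{cor}, we compute
\begin{align*}
\dot W={}&(F-F^\delta)(t,X_1,V_1)-(F-F^\delta)(t,X_2,V_1)\\
&+\big(u(V_1)-u(V_2)\big)\wedge B(t,X_2)-\big(u(V_1)-u(V_2)\big)\cdot\nabla_xG(t,X_2,V_1)\\
&-\dot V_1\cdot\big(\nabla_vG(t,X_1,V_1)-\nabla_vG(t,X_2,V_1)\big).
\end{align*}
As $|\dot V_1|\le C\Lambda$, the last two lines are bounded by $C\Lambda^2R$, and so is $\dot X_1-\dot X_2$. Therefore, $dtd\pi$-almost everywhere,
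\[
|\dot R|\le C\Lambda^2R+C|w^e(t,X_1)-w^e(t,X_2)|+C\sum_i|w^h-w^\delta|(t,X_i).
\]
We divide by $\delta+R$ and integrate from the meeting time. By \eqref{occ} and \eqref{ell},
\[
\int\sup_I\log\Big(1+\frac R\delta\Big)d\pi\le C_\kappa+C\iint_IY\,dtd\pi,\qquad
Y=\min\Big(\sum_iU_1(t,X_i),\ \frac1\delta\sum_i|w^e|(t,X_i)\Big).
\]
The set $\{Y>s\}$ has $dtd\pi$-measure at most $C\min(1,\kappa/s,1/(\delta s)^2)$. Using these three bounds on $(0,1)$, $(1,\delta^{-2})$ and $(\delta^{-2},\infty)$ respectively, we find $\iint Y\le C+C\kappa|\log\delta|$, with $C$ independent of $\kappa$ and $\delta$.

If the two characteristics differ, $\sup_IR$ has a positive lower bound independent of $\delta$. Indeed $R\ge|X_1-X_2|$, and $R=|V_1-V_2|$ when $X_1\equiv X_2$. Dividing by $|\log\delta|$ and applying Fatou's lemma, we see that this event has $\pi$-measure at most $C\kappa$. Since $\kappa$ is arbitrary, the lemma follows.
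\end{proof}

We return to the two velocity laws of the introduction. Let $I$ be an open interval and assume \eqref{sources} on $I\times\R^3$. Consider a locally bounded $g$ such that $\cT g=S\in L^1_\loc$ on $I\times\R^3\times\V$. We shall prove that $g$ is transported by a flow.

\smallskip
\emph{Localization.} The question is local. Adding a constant to $g$ and multiplying by a cutoff function, we may assume that $g\ge0$ is compactly supported in $I\times\R^3\times\V$, with $S\in L^1$. Next we multiply $(E,B)$ by a cutoff function of $(t,x)$, and $u$ by a radial cutoff function compactly supported in $\V$, both equal to $1$ near the support of $g$. This preserves \eqref{sources}, the equation of $g$ and the identity $\nabla_v\cdot F=0$, and now $|u|\le c<1$.

After a translation in time, choose $T$ and $\ell$ so that $g$ is supported in $(0,T)\times(-\ell,\ell)^6$, $u$ in $(-\ell,\ell)^3$, and the fields in $(0,T)\times(T-\ell,\ell-T)^3$. Then $(u,F)$ defines an integrable divergence-free field on the torus $\T^6=(\R/2\ell\mathbb Z)^6$. Lemma \ref{two} applies to pairs of characteristics on $\T^6$ whose occupation measures have bounded densities. Indeed, lift them so that they meet at some $x\in[-\ell,\ell)^3$. Since $|\dot X_i|\le1$, the lifts never see the other periodic copies of the fields.

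\smallskip
\emph{The flow.} By Ambrosio's superposition principle \cite{AC}, applied to the solution $1$ of the continuity equation, there is a measure on the characteristics $[0,T]\to\T^6$ whose marginal at each time is the Lebesgue measure. Draw two characteristics from it independently, conditionally on their position at a time $s$. By Lemma \ref{two}, they coincide, so that a characteristic is almost surely determined by its position at time $s$. The time $s$ may be fixed, or uniformly distributed in $(0,T)$.

We thus obtain characteristics $t\mapsto Z_t(q)$, issued from almost every $q\in\T^6$, such that each $Z_t$ and the map $\Psi(t,q)=(t,Z_t(q))$ preserve the Lebesgue measure and are invertible up to null sets.

\smallskip
\emph{The equation along the flow.} The vector field $g\,(1,u,F)$ on $\R^7$ is integrable and compactly supported, with divergence $S\in L^1$. Smirnov's decomposition theorem \cite{Sm} (see \cite{BB} for this form) provides a finite measure $\eta$ on characteristics $\gamma:[t^-,t^+]\to\R^6$, with $t^-<t^+$ depending on $\gamma$, such that
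\[
\iint_{t^-}^{t^+}\phi(t,\gamma(t))\,dtd\eta=\int\phi\,g\qquad\text{for all Borel }\phi\ge0 .
\]
Moreover, the initial point $(t^-,\gamma(t^-))$ has the density $S_+=\max(S,0)$ and the final point $(t^+,\gamma(t^+))$ has the density $S_-=\max(-S,0)$.

Define the labels $q^\pm$ of $\gamma$ by $(t^\pm,q^\pm)=\Psi^{-1}(t^\pm,\gamma(t^\pm))$. The law of $q^\pm$ has the integrable density $\varrho^\pm(q)=\int_0^TS_\mp\circ\Psi(t,q)\,dt$. On the set where $\varrho^\pm(q^\pm)\le k$, the curves $\gamma$ and $t\mapsto Z_t(q^\pm)$ have occupation densities bounded by $\|g\|_\infty$ and $k$, and they meet at time $t^\pm$. By Lemma \ref{two}, and since $k$ is arbitrary,
\[
\gamma(t)=Z_t(q^-)=Z_t(q^+)\quad\text{on }[t^-,t^+],\qquad\text{for $\eta$-almost every }\gamma .
\]
The law of $(t,q^\pm)$ under $dtd\eta$ is absolutely continuous. Hence $\Psi^{-1}(t,\gamma(t))=(t,q^\pm)$ for almost every $(t,\gamma)$, and in particular $q^-=q^+$. For any test function $\phi(t,q)$, we deduce that
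\[
\int\partial_t\phi\;g\circ\Psi=\iint_{t^-}^{t^+}\partial_t\phi(t,q^-)\,dtd\eta
=\int\big(\phi(t^+,q^+)-\phi(t^-,q^-)\big)d\eta=-\int\phi\;S\circ\Psi .
\]
That is, $\partial_t(g\circ\Psi)=S\circ\Psi$.

For $\beta\in C^1(\R)$, the one-dimensional chain rule now gives $\partial_t\beta(g\circ\Psi)=(\beta'(g)S)\circ\Psi$. We multiply by $\phi\circ\Psi$, which is absolutely continuous in time with derivative $(\cT\phi)\circ\Psi$, and we integrate. This gives $\cT\beta(g)=\beta'(g)S$.

Finally, $g(t)=\tilde g(t)\circ Z_t^{-1}$ for almost every $t$, where $\tilde g(t)=\int_0^tS\circ\Psi\,ds$ is continuous with values in $L^1$. The function $\tilde g(t)\circ Z_t^{-1}$ is also continuous with values in $L^1$, because its distance to any continuous function $\phi$ equals $\|\tilde g(t)-\phi\circ Z_t\|_{L^1}$, which is continuous in $t$. This proves the following result.

\begin{theorem}\label{chain}
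Let $E,B\in L^2_\loc(I\times\R^3)$ satisfy \eqref{sources}. Let $g\in L^\infty_\loc$ and $S\in L^1_\loc$ satisfy $\cT g=S$ on $I\times\R^3\times\V$. Then $\cT\beta(g)=\beta'(g)S$ on this set for every $\beta\in C^1(\R)$, and $g$ has a representative in $C(I;L^1_\loc(\R^3\times\V))$.
\end{theorem}

In particular, every bounded weak solution of the relativistic Vlasov-Maxwell system with $E,B\in L^2_\loc$ and $\rho\in L^1_\loc$ is renormalized.

\section{Weak stability of approximate solutions}

We fix data such that
\begin{equation}\label{data}
f^\ini\ge0,\qquad\cH^\ini<\infty,\qquad\nabla_x\cdot E^\ini=\int f^\ini dv-1,\qquad\nabla_x\cdot B^\ini=0 .
\end{equation}
We first construct a measure-valued solution by the methods of \cite{DLb,DLe,L1,L3}. We give the argument because we need it for both velocity laws, together with the bound \eqref{dom} below.

\smallskip
\emph{Approximation.} Let $\mathcal C_k$ be the set of collisions for which $e(v)+e(v_*)$, $A(v,v_*)$ and $A(v',v'_*)$ are at most $k$. Put $b_k=b\mathbf 1_{\mathcal C_k}$ and $\mu_k=\mathbf 1_{\mathcal C_k}\mu$. The measures $\mu_k$ satisfy (H1) and increase to $\mu$. Their marginals in $(v,v_*)$ have bounded, compactly supported densities. Define
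\[
Q_n(f)=\iint\chi_n\,(f'f'_*-ff_*)\,b_n\,dv_*d\sigma=:Q_n^+-fL_n,\qquad
\chi_n=\Big(1+\frac{f+f_*+f'+f'_*}n\Big)^{-1}.
\]
The integrand is a globally Lipschitz function of the four nonnegative densities. Thus $Q_n$ is globally Lipschitz on nonnegative functions, in $L^1$ and in $L^\infty$, and $L_n\le C_n$. By (H1), $Q_n$ conserves mass and energy, and $-\int Q_n(f)\log f\,dv=\frac14\int d_n\,dv$, where
\[
d_n=\iint\chi_n(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\;b_n\,dv_*d\sigma\ge0 .
\]

On the torus $\T^3_n=(\R/2n\mathbb Z)^3$, identified with $[-n,n)^3$, let $\Pi_n$ be the orthogonal projection onto the frequencies $|\xi|\le n$. For $0\le t\le n$, we solve
\[
(\partial_t+u\cdot\nabla_x+F_n\cdot\nabla_v)f_n=Q_n(f_n),\qquad
\partial_tE_n-\nabla_x\wedge B_n=-\Pi_nj_n,\qquad\partial_tB_n+\nabla_x\wedge E_n=0,
\]
with the data $\max(M/n,\min(f^\ini,nM))$, $\Pi_nE^\ini$ and $\Pi_nB^\ini$. Their entropy is at most $\cH^\ini$.

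To do so, take fields continuous in time with values in the finite-dimensional range of $\Pi_n$. Their flow is smooth and preserves volume, and $|V|$ varies at a bounded rate along it. Picard's iteration along the flow gives a unique $f_n$, which satisfies $C^{-1}\exp(-C|v|^2)\le f_n\le C\exp(-|v|)$ for some $C$. The current $j_n$ depends continuously on the fields in $L^\infty_tL^1_x$, and stays bounded when they do. Solving Maxwell's equations with the source $-\Pi_nj_n$ therefore defines a continuous compact map on the fields. At a fixed point of $s$ times this map, with $0\le s\le1$, the quantity $s\int f_ne+\frac12\int(|E_n|^2+|B_n|^2)$ is conserved. Schaefer's theorem then provides a solution. The bounds on $f_n$ justify the entropy computation, which gives
\begin{equation}\label{entn}
\cH_n(t)+\frac14\int_0^t\!\!\int_{\T_n^3\times\R^3}d_n\,dxdvds\le\cH^\ini ,
\end{equation}
where $\cH_n$ is the entropy on $\T_n^3$.

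\smallskip
\emph{Compactness.} We extract subsequences without further mention. We write $\cO=(0,T)\times K$, where $K\subset\R^3$ is any compact set. By \eqref{entn} and Young's inequality,
\begin{equation}\label{bound}
\sup_t\int_{K\times\R^3}f_n(1+e+\log^+f_n)\,dxdv\le C(1+|K|)
\end{equation}
for $K\subset[-n,n]^3$. In particular $(1+|u|)f_n$ is weakly compact in $L^1(\cO\times\R^3)$. We claim that
\begin{equation}\label{tail}
\lim_{k\to\infty}\sup_n\int_\cO\int_{|v|\le R}f_{n*}\,d(\mu-\mu_k)\,dtdx=0 .
\end{equation}
Indeed, the inner integral is $\int f_{n*}r_k(v_*)\,dv_*$, where $r_k\le a_R$ and $r_k\downarrow0$ almost everywhere. Large $v_*$ are controlled by (H2) and \eqref{bound}, and bounded $v_*$ by the equi-integrability of $f_n$. On the other hand, for fixed $k$, the four functions $f_n,f_{n*},f'_n,f'_{n*}$ are bounded and equi-integrable in $L^1(\cO\times\mathcal C_k,dtdxd\mu_k)$. So $\chi_n\to1$ in measure on that space.

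It follows that $L_n\le L(f_n)$ is locally equi-integrable, and that $L(f_n)-L_n\to0$ in $L^1_\loc$. For $\lambda>1$, the elementary inequality
\begin{equation}\label{ark}
X\le\lambda Y+\frac{(X-Y)\log(X/Y)}{\log\lambda}
\end{equation}
gives $Q_n^+\le\lambda f_nL_n+d_n/\log\lambda$. Hence $Q_n^+/(1+f_n)$ is locally equi-integrable too. For admissible $\beta$, this controls the right-hand side of
\begin{equation}\label{eqn}
(\partial_t+u\cdot\nabla_x)\beta(f_n)+\nabla_v\cdot\big(F_n\beta(f_n)\big)=\beta'(f_n)(Q_n^+-f_nL_n).
\end{equation}
The functions $\beta(f_n)$ are thus weakly equicontinuous in time. So, along a single subsequence, $f_n(t)$ generates a Young measure $P_t$ for every $t$. The averages $\av\beta$ are weakly continuous and equal $\beta(f^\ini)$ at $t=0$, and $f_n(t)\rightharpoonup f(t)=\av z$.

Fix a smooth concave nondecreasing $\beta_1$, equal to $z$ on $[0,1]$ and constant on $[2,\infty)$. Set
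\[
\beta_N(z)=N\beta_1(z/N),\qquad g_N=\av{\beta_N}.
\]
Then $g_N\uparrow f$. By \eqref{bound}, both $f_n-\beta_N(f_n)$ and $f-g_N$ are $O(1/\log N)$ in $L^1(K\times\R^3)$, uniformly in $t$ and $n$. In particular, $f$ is weakly continuous in time.

For a test function $\phi$, we have $\|\phi-\Pi_n\phi\|_\infty=O(n^{-m})$ for every $m$, whereas $\|j_n\|_{L^1(\T^3_n)}=O(n^3)$. The fields therefore converge weakly at every time to weakly continuous $E$ and $B$, which take the right initial values and solve the two evolution equations in \eqref{Max}. The continuity equation also passes to the limit, and it propagates the constraints \eqref{data}.

We now use the averaging lemma in the following form \cite{DLM,LPT}. Suppose that $\phi_n$ is bounded in $L^\infty$, and that $(\partial_t+u\cdot\nabla_x)\phi_n=\nabla_v\cdot H_n+S_n$ with $H_n$ and $S_n$ bounded in $L^1_\loc$. Then $\int\phi_n\psi(v)\,dv$ is relatively compact in $L^p_\loc$ for $p<\infty$ and $\psi\in C_c^\infty$. (It applies to both velocity laws, because $u$ is a diffeomorphism onto its image.) Applying it to \eqref{eqn} and testing against tensor products, we obtain:
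\begin{itemize}
\item[(i)] $F_n\beta(f_n)\rightharpoonup F\av\beta$ in the sense of distributions;
\item[(ii)] $\prod_{i=1}^m\beta_N(f_n)(t,x,v_i)\rightharpoonup\prod_{i=1}^mg_N(t,x,v_i)$ weakly-$*$ in $L^\infty(\cO\times\R^{3m})$, for every $m$;
\item[(iii)] $\rho_n\to\rho$ and, in view of \eqref{tail}, $L_n\to L(f)$, strongly in $L^1_\loc$.
\end{itemize}
By (iii), $\beta'(f_n)f_nL_n\rightharpoonup\av{z\beta'}L(f)$.

\smallskip
\emph{The gain term.} Let $\Gamma_n^{k,N}$ and $\Gamma^{k,N}$ be the gain terms, with the kernel $b_k$, of $\beta_N(f_n)$ and $g_N$ respectively. We claim that
\begin{equation}\label{gain}
\Gamma_n^{k,N}\to\Gamma^{k,N}\quad\text{strongly in }L^2(\cO\times\R^3).
\end{equation}
This is a form of the compactness theorem of Lions \cite{L1}, and the following proof covers both models.

Weak convergence follows from (H1) and from (ii) with $m=2$. Next, $\int(\Gamma_n^{k,N})^2dv$ is the integral of $\prod_{i=1}^4\beta_N(f_n)(v_i)$ against a fixed finite measure on $\R^{12}$. This measure is the image of $b_k(v,v_*,\sigma)\,b_k(v,w_*,\omega)\,dvdv_*d\sigma dw_*d\omega$ under the map which gives the outcomes $(v',v'_*,w',w'_*)$ of the two collisions. Given these outcomes, $v$ is subject to the two equations
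\[
e(v)+e(v'+v'_*-v)=e(v')+e(v'_*),\qquad e(v)+e(w'+w'_*-v)=e(w')+e(w'_*).
\]
Their gradients in $v$ are $u(v)-u(v_*)$ and $u(v)-u(w_*)$, which are linearly independent for almost every $(v,v_*,w_*)$. At such a point, the implicit function theorem provides a smooth local right inverse of the map. The map is thus a submersion almost everywhere, and the image measure is absolutely continuous. By (ii) with $m=4$, the $L^2$ norms converge, which proves \eqref{gain}.

Let $\mathcal X$ be the set of collisions which lie outside $\mathcal C_k$ or for which $\max(f'_n,f'_{n*})>N$. For $n\ge k$, \eqref{ark} yields
\[
\frac{|Q_n^+-\Gamma_n^{k,N}|}{1+f_n}\le4N^2\iint(1-\chi_n)\,b_k\,dv_*d\sigma+\lambda\iint_{\mathcal X}f_{n*}\,b\,dv_*d\sigma+\frac{d_n}{\log\lambda}.
\]
We integrate over $\cO\times\{|v|\le R\}$ and let $n$, $N$, $k$ and $\lambda$ tend to infinity, in this order. The first term vanishes in the limit. So does the second, by \eqref{tail} and because the part of $\mathcal X$ inside $\mathcal C_k$ has $dtdxd\mu_k$-measure at most $C_k/N$. The third is $O(1/\log\lambda)$.

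Now let $\theta$ be continuous, with $(1+z)\theta(z)$ bounded. By \eqref{gain} and the last estimate, any weak limit of $\theta(f_n)Q_n^+$ is the limit in $L^1_\loc$ of $\av\theta\Gamma^{k,N}$, as $N\to\infty$ and then $k\to\infty$. But $\Gamma^{k,N}\uparrow Q^+(f,f)$. Monotone convergence for $\theta=1/(1+z)$, followed by dominated convergence for general $\theta$, shows that
\begin{equation}\label{gainlim}
\theta(f_n)Q_n^+\rightharpoonup\av\theta\,Q^+(f,f)\quad\text{in }L^1_\loc .
\end{equation}
This completes the proof of \eqref{mv}. By Jensen's inequality, it also shows that $Q^+(f,f)/(1+f)\in L^1_\loc$.

\smallskip
\emph{The entropy inequality.} Lower semicontinuity gives $\overline\cH(t)\le\liminf\cH_n(t)$. By (iii) and Egorov's theorem, $\rho_n$ is uniformly bounded on a subset of $\cO$ of almost full measure. On this subset,
\[
\int\big|f_nf_{n*}-\beta_N(f_n)\beta_N(f_{n*})\big|\,d\mu_k\le C_k\int f_n\mathbf 1_{\{f_n>N\}}\,dv .
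\]
Together with (ii), this implies that $\chi_nf_nf_{n*}\rightharpoonup ff_*$ there, weakly in $L^1(dtdxd\mu_k)$. By (H1), the same holds for the primed products. The function $(X-Y)\log(X/Y)$ is convex and homogeneous of degree one. Exhausting the domain and letting $k\to\infty$, we get $\int_0^t\!\int D(f)\le\liminf\frac14\int_0^t\!\iint d_n$. Thus $(f,E,B)$ is a measure-valued solution.

\smallskip
\emph{From the Young measure to the density.} The fields satisfy \eqref{sources}, and $g_N$ is a bounded solution of \eqref{mv} with $\beta=\beta_N$. We can therefore renormalize a second time, as Lions does in \cite{L3} for Sobolev forces. By Theorem \ref{chain}, for every admissible $\beta$,
\begin{equation}\label{second}
\cT\beta(g_N)=\beta'(g_N)\big(\av{\beta_N'}Q^+(f,f)-\av{z\beta_N'}L(f)\big)\qquad\text{on }(0,\infty)\times\R^3\times\V .
\end{equation}
The right-hand side converges almost everywhere to $\beta'(f)Q(f,f)$. To dominate it, observe that $0\le z\beta_N'\le\beta_N$ and $0\le\beta_N'\le1$. Hence $\av{z\beta'_N}\le g_N$ and
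\[
\beta_N'(f_n)Q_n^+\le2\beta_N(f_n)L_n+\frac{d_n}{\log2}.
\]
Let $d\in L^1_\loc$ be the absolutely continuous part of a weak-$*$ limit of the $d_n$. By \eqref{gainlim} and (iii),
\begin{equation}\label{dom}
\av{\beta_N'}Q^+(f,f)\le2g_NL(f)+\frac d{\log2}\qquad\text{almost everywhere.}
\end{equation}
The right-hand side of \eqref{second} is thus bounded by $C(L(f)+d)$, uniformly in $N$. Dominated convergence gives \eqref{ren}.

By Theorem \ref{chain} again, the weakly continuous function $g_N$ is strongly continuous in $L^1_\loc(\R^3\times\V)$ for $t>0$. It is also strongly continuous at $t=0$, because $g_N^2\le\av{\beta_N^2}$ and $\av{\beta_N^2}\rightharpoonup g_N(0)^2$ as $t\to0$. The same is true of the uniform limit $f$. We have arrived at our main result.

\begin{theorem}\label{main}
Let $b$ satisfy {\rm(H1)} and {\rm(H2)}, and let the initial data satisfy \eqref{data}. Then \eqref{VB}--\eqref{Max} has a global measure-valued solution which is a renormalized solution on $\V$, and whose density belongs to $C([0,\infty);L^1_\loc(\R^3\times\V))$. In particular:
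\begin{itemize}
\item[(a)] the relativistic Vlasov-Maxwell-Boltzmann system has a global renormalized solution, without defect measure, satisfying the entropy inequality;
\item[(b)] for the Newtonian system, $\cT\beta(f)=\beta'(f)Q(f,f)$ holds on $\{|v|<1\}$ for every admissible $\beta$.
\end{itemize}
\end{theorem}

\section{A refined statement above the speed of light}

For $|u(v)|\ge1$, the symbol $\tau+u(v)\cdot\xi$ vanishes at some points of the light cone, and the corrector \eqref{cor} is no longer available. If $P$ were a Dirac mass, \eqref{mv} would still be the renormalized equation at all velocities. We cannot prove this, but one can come arbitrarily close by accepting a defect measure, as in \cite{AS}. We use a restarting device which is familiar for dissipative solutions of the Euler system \cite{Fe}.

\begin{theorem}\label{small}
Under the assumptions of Theorem \ref{main}, and for every $\varepsilon>0$, the solution can be chosen so that
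\[
\int_{\R^6}\big(\av{z\log z}-f\log f\big)(t)\,dxdv\le\varepsilon\qquad\text{for all }t\ge0,
\]
provided that $\av\beta$ is allowed to jump at no more than $\cH^\ini/\varepsilon$ times. These jumps add to the right-hand side of \eqref{mv} a measure which is nonnegative for concave $\beta$. The other conclusions of Theorem \ref{main}, including \eqref{ren}, are unchanged.
\end{theorem}

\begin{proof}
Take a solution from Theorem \ref{main}. Since $\cH$ is lower semicontinuous in time, the set $\{t:\cH(t)\le\cH^\ini-\varepsilon\}$ is closed. Let $t_1>0$ be its first point, with $t_1=\infty$ if it is empty. For $t<t_1$, we have $\overline\cH(t)-\cH(t)\le\cH^\ini-\cH(t)<\varepsilon$.

If $t_1<\infty$, the triple $(f,E,B)(t_1)$ satisfies \eqref{data}. We apply Theorem \ref{main} from these data, and we repeat the procedure. Each step lowers $\cH\ge0$ by at least $\varepsilon$, which bounds the number of steps, and the entropy inequalities add up. At a restarting time, $\av\beta$ jumps by $\beta(f)-\av\beta$, which is nonnegative for concave $\beta$. The density $f$ remains strongly continuous on $\R^3\times\V$, so that \eqref{ren} holds across these times.
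\end{proof}

By Pinsker's inequality, such a solution satisfies $\int_{K\times\R^3}\av{|z-f|}\,dxdv\le C_K\sqrt\varepsilon$ at all times, for every compact $K\subset\R^3$. We do not know whether $\varepsilon=0$ can be reached for Newtonian particles.

\end{document}
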